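\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\ETF}{\operatorname{ETF}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}}
\newcommand{\bfO}{\mathbf{O}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfZ}{\mathbf{Z}}
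\newcommand{\bfone}{\mathbf{1}}
\newcommand{\bfLambda}{\boldsymbol{\Lambda}}
\newcommand{\bfPi}{\boldsymbol{\Pi}}
\newcommand{\bfXi}{\boldsymbol{\Xi}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\abs}[1]{|{#1}|}
\newcommand{\set}[1]{\{{#1}\}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\romani}{\renewcommand{\labelenumi}{(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\begin{document}
\title{Complex Equiangular Tight Frames Exist\\for a Positive Proportion of All Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}
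\maketitle

\begin{abstract}
An equiangular tight frame (ETF) is a system of $n$ unit vectors in a $d$-dimensional space that meets the Welch bound on coherence.
The basic problem about ETFs is to decide for which pairs $(d,n)$ they exist.
The known constructions reach only a very sparse set of pairs, and it has been conjectured that a divisibility condition rules out almost all others.
We show that the opposite is true in the complex setting.
For every $\varepsilon>0$ there is an integer $M$ such that a complex ETF exists whenever $d$ and $n$ are multiples of $M$ with $\varepsilon\leq d/n\leq 1-\varepsilon$.
Thus complex ETFs exist for a positive proportion of all pairs $(d,n)$, every rational number greater than one is the redundancy of infinitely many of them, and Fickus's divisibility conjecture is false.
The proof starts from a banded orthogonal projection of arbitrary rank, and conjugates boundedly many such projections into a single matrix whose off-diagonal entries all have the same modulus.
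\end{abstract}

\section{Introduction}

How far apart can $n$ lines through the origin of $\bbC^d$ be?
When $n>d$, Welch~\cite{Welch74} showed that any unit vectors $\set{\bfphi_i}_{i=1}^n$ in $\bbC^d$ satisfy
\begin{equation}
\label{eq.Welch}
\max_{i\neq j}\abs{\ip{\bfphi_i}{\bfphi_j}}\geq\biggl[\frac{n-d}{d(n-1)}\biggr]^{\frac12}.
\end{equation}
The left side is the \textit{coherence} of the vectors.
The systems that give equality are the \textit{equiangular tight frames}~\cite{StrohmerH03}.
We call such a system an $\ETF(d,n)$, and call $\frac nd$ its \textit{redundancy}.
ETFs are used in communications~\cite{StrohmerH03}, erasure coding~\cite{HolmesP04} and quantum information theory~\cite{Zauner99}, and the main problem in the subject is to determine the sizes $(d,n)$ for which they exist.

For real ETFs there are strong integrality conditions~\cite{SustikTDH07}.
For complex ETFs with $1<d<n-1$, the known necessary conditions are the Gerzon bound $n\leq d^2$, the recent exclusion of $d^2-d+1<n<d^2$~\cite{FickusJM26}, and the same two conditions with $n-d$ in place of $d$.
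None of these applies to large frames when $d$ and $n-d$ are both proportional to $n$.
On the side of existence, there are ETFs from difference sets~\cite{XiaZG05,DingF07} and Steiner systems~\cite{GoethalsS70,FickusMT12}.
Fickus, Mixon and Jasper~\cite{FickusMJ16} modified the Steiner construction with hyperovals, and obtained a complex $\ETF(19,76)$, a size for which there is no real ETF.
Later work unified these families with group divisible designs~\cite{FickusJ19} and found others with tensor products~\cite{FickusM21}.
There has also been much progress on the case $n=2d$~\cite{FallonI25,IversonJM24,Glazyrin26}.
See~\cite{FickusM15} for a survey of the earlier constructions.

To our knowledge, the size of every ETF in the literature satisfies the following condition:
\begin{equation}
\label{eq.divisibility}
\text{one of $d$, $n-d$ and $n-1$ divides the product of the other two.}
\end{equation}
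Fickus conjectured that~\eqref{eq.divisibility} is necessary~\cite{Mixon15,JasperKM19}.
Only $x^{1+o(1)}$ of the pairs with $d<n\leq x$ satisfy it.
The conjecture is thus a precise form of the common belief, expressed in~\cite{SustikTDH07,FickusMJ16} for example, that ETFs are rare.

In this paper, we show that complex ETFs are not rare.
We prove that for every $\varepsilon>0$ there is a positive integer $M$ such that a complex $\ETF(d,n)$ exists whenever
\begin{equation}
\label{eq.new parameters}
M\mid d,\qquad M\mid n,\qquad \varepsilon\leq\frac dn\leq1-\varepsilon.
\end{equation}
This is Theorem~\ref{thm.main} below.
Here $d$ and $n$ vary independently, so the pairs~\eqref{eq.new parameters} have positive density, and almost all of them violate~\eqref{eq.divisibility}.
It also follows that the Welch bound is sharp to within a factor of $1+O(1/n)$ for \textit{every} pair $(d,n)$ in this range of redundancies.
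Our $M$ is enormous, and we do not know whether it can be taken to be $1$ when $n$ is large.

The proof builds on the Steiner construction, which in effect conjugates a very sparse projection by a block diagonal matrix of Hadamard matrices.
There, the nonzero entries of the sparse projection must all have one prescribed modulus, and this is what restricts $(d,n)$.
We instead start from banded projections whose entries are almost arbitrary.
We then cut a few of these entries into pieces of whatever sizes and phases are needed to bring the others up to a common modulus.

The next section fixes terminology and lists the known results we use.
Section~III contains the construction.
In Section~IV we derive the consequences mentioned above and pose some problems.

\section{Background}

\subsection{Equiangular tight frames and sparse projections}

By a \textit{projection} we mean a complex matrix $\bfP$ with $\bfP^2=\bfP=\bfP^*$.
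Up to scaling, the Gram matrices of $\ETF(d,n)$ are the $n\times n$ projections whose diagonal entries are $\frac dn$ and whose off-diagonal entries have constant modulus~\cite{StrohmerH03,HolmesP04}.
Replacing $\bfP$ with $\bfI-\bfP$ turns an $\ETF(d,n)$ into an $\ETF(n-d,n)$.
A matrix is \textit{flat} if all its entries have the same modulus.
We write $\bfone$ and $\bfJ$ for all-ones vectors and matrices, and $\bfe_i$ for standard basis vectors.

We regard a projection as a graph.
Its \textit{vertices} are its row indices.
Distinct vertices $a,b$ form an \textit{edge} $ab$ if $\bfP(a,b)\neq0$, and the \textit{weight} of this edge is $\abs{\bfP(a,b)}^2\leq1$.
Since $\bfP^2=\bfP$, every vertex $a$ satisfies
\begin{equation}
\label{eq.row}
\sum_{b\neq a}\abs{\bfP(a,b)}^2=\bfP(a,a)-\bfP(a,a)^2.
\end{equation}
We say $\bfP$ has \textit{bandwidth} at most $w$ if its vertices can be listed so that the ends of every edge are at most $w$ places apart.
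All degrees are then at most $2w$.
Given an $\ell\times\ell$ unitary matrix $\bfU_a$ for each vertex $a$, the corresponding \textit{lift} of $\bfP$ is the block matrix whose $(a,b)$ block is $\bfP(a,b)\bfU_a^{}\bfU_b^*$.
It is unitarily equivalent to $\bfP\otimes\bfI$, so it is a projection, and its bandwidth is less than $\ell(w+1)$.
Each vertex of $\bfP$ becomes $\ell$ mutually nonadjacent \textit{copies} with the same diagonal entry.

Steiner ETFs have a short description in these terms.
Take a Steiner system with blocks of size $k$, in which every point lies in $r$ blocks.
Form the direct sum of one matrix $\frac1k\bfJ$ for each block and one $1\times1$ zero matrix for each point.
Each point then owns $r+1$ vertices, and the vertices of two different points are joined by exactly one edge.
Conjugating the vertices of each point by a flat unitary matrix spreads every edge evenly over an $(r+1)\times(r+1)$ block, and the result is the Gram matrix of an ETF.

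We will use the fact that if these flat matrices are \textit{real}, then a block can hold two edges.
Indeed, if the two edges have entries $z$ and $z'$, then the entries of the block are proportional to $\pm z\pm z'$, and
\begin{equation}
\label{eq.Pythagoras}
\abs{\pm z\pm z'}^2=\abs{z}^2+\abs{z'}^2\qquad\text{whenever $z'/z$ is purely imaginary.}
\end{equation}

Small bandwidth matters to us mainly because of the following fact.

\begin{lemma}
\label{lem.color}
If a list of vertices is partitioned into parts, then for any $w$ it can be colored with $w+1$ colors so that two vertices at most $w$ places apart have the same color if and only if they lie in the same part.
\end{lemma}

\begin{proof}
Color the vertices in order.
If one of the $w$ preceding vertices lies in the part of the current vertex, reuse its color.
Otherwise use a color that none of them has.
\end{proof}

\subsection{Hadamard matrices, primes and expanders}

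A \textit{Hadamard order} is the size of a real Hadamard matrix.
Real orthogonal matrices $\bfA_1,\dotsc,\bfA_j$ are \textit{mutually unbiased} if $\bfA_i^{}\bfA_{i'}^\rmT$ is flat for all $i\neq i'$.
Besides the prime number theorem and Lagrange's four-square theorem, we use the following results.
\begin{enumerate}
\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item
Products of Hadamard orders are Hadamard orders.
For every odd prime $p$, $2(p+1)$ is a Hadamard order~\cite{Paley33}.
For every positive integer $j$, $2^tj$ is a Hadamard order for all large $t$~\cite{Seberry76}.
\item
For every $j$ and every sufficiently large Hadamard order $h$, there are $j$ mutually unbiased real orthogonal matrices of size $h^2$.
This is the construction of~\cite{WocjanB05}, applied to a real Hadamard matrix and $j-2$ mutually orthogonal Latin squares of order $h$, which exist by~\cite{ChowlaES60}.
\item
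Every large odd integer $x$ is a sum of three primes, each equal to $(\frac13+o(1))x$; see~\cite{MatomakiMS17}.
\item
For a prime $v$, let $\sigma_1(i)=i+1$ and $\sigma_2(i)=i^{-1}$ act on $\bbF_v$, with $\sigma_2(0)=0$.
There is an absolute constant $\kappa>0$ such that for every $A\subseteq\bbF_v$ with $\abs{A}\leq\frac v2$, at least $\kappa\abs{A}$ pairs $(i,\sigma)\in\bbF_v\times\set{\sigma_1,\sigma_2}$ have exactly one of $i$ and $\sigma(i)$ in $A$; see~\cite[Section~2.2]{HooryLW06}.
\end{enumerate}

The next lemma is known in substance~\cite{Kharaghani85,FickusJMP17}.
We include its short proof.

\begin{lemma}
\label{lem.symmetric Hadamard}
For every Hadamard order $N$ there is a symmetric $\set{\pm1}$-valued matrix $\bfF$ of size $4N^2$ that has ones on its diagonal, eigenvalues $\pm2N$ with multiplicities $N(2N\pm1)$, and an orthogonal basis of $\set{\pm1}$-valued eigenvectors.
\end{lemma}

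\begin{proof}
Let $\bfh_0,\dotsc,\bfh_{2N-1}$ be the columns of a Hadamard matrix of size $2N$.
Let $\bfPi_0=\bfI$, and let $\bfPi_1,\dotsc,\bfPi_{2N-1}$ be the adjacency matrices of perfect matchings that partition the complete graph on $2N$ vertices.
Put $\bfF=\sum_l\bfPi_l\otimes\bfh_l^{}\bfh_l^\rmT$.
If $\bfPi_l\bfx=\pm\bfx$, then $\bfx\otimes\bfh_l$ is an eigenvector of $\bfF$ with eigenvalue $\pm2N$.
For $l\neq0$, a row permutation of the Kronecker product of Hadamard matrices of sizes $N$ and $2$ diagonalizes $\bfPi_l$, with $N$ eigenvalues of each sign.
For $l=0$, any Hadamard matrix of size $2N$ does, with all eigenvalues $1$.
\end{proof}

Below, $\norm{\cdot}_\infty$ is the largest modulus of an entry.

\begin{lemma}
\label{lem.flow}
Let $\bfD$ be a real symmetric matrix indexed by $\bbF_v$ with $\bfD\bfone=0$.
Then $\bfD$ is a linear combination of the matrices $\bfZ+\bfZ^\rmT$, where
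\begin{equation}
\label{eq.moves}
\bfZ=(\bfe_i-\bfe_{\sigma(i)})(\bfe_j-\bfe_{\sigma'(j)})^\rmT,\qquad i,j\in\bbF_v,\quad\sigma,\sigma'\in\set{\sigma_1,\sigma_2},
\end{equation}
with one real coefficient for each $(i,\sigma,j,\sigma')$, of modulus at most $\kappa^{-2}\norm{\bfD}_\infty$.
\end{lemma}

\begin{proof}
Let $\bfB$ be the matrix with columns $\bfe_i-\bfe_{\sigma(i)}$.
If the entries of a real vector $\bfx$ sum to zero, then their sum over a set $A$ is at most $\min\set{\abs{A},v-\abs{A}}\norm{\bfx}_\infty$.
By (F4) and the max-flow min-cut theorem, $\bfx=\bfB\bff$ for some $\bff$ with $\norm{\bff}_\infty\leq\kappa^{-1}\norm{\bfx}_\infty$.
Applying this to each column of $\bfD$ gives $\bfD=\bfB\bfA$ with $\norm{\bfA}_\infty\leq\kappa^{-1}\norm{\bfD}_\infty$.
Since $\bfD\bfone=0$, we may replace $\bfA$ with $\bfA(\bfI-\frac1v\bfJ)$, which at most doubles its norm.
The rows of $\bfA$ now sum to zero, so $\bfA=\bfC\bfB^\rmT$ with $\norm{\bfC}_\infty\leq2\kappa^{-2}\norm{\bfD}_\infty$.
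Finally, average $\bfD=\bfB\bfC\bfB^\rmT$ with its transpose.
\end{proof}

\section{New ETFs from sparse projections}

The construction has three stages, which we present in reverse order.
We first show that a banded projection yields an ETF if its edges can be suitably arranged into singletons and pairs of equal weight.
We next show how to produce such an arrangement when only certain total weights are correct.
We then construct banded projections of any given rank that have those total weights.

\subsection{From scaffolds to ETFs}

Fix $\rho,\gamma>0$, a finite abelian group $\calG$ and a positive integer $N$.
Our goal is a projection with diagonal entries $\rho$ and off-diagonal entries of modulus $\gamma$.
For $m\geq4N+2\abs{\calG}$, let $\bfXi_m$ be the $m\times m$ block diagonal matrix with
\begin{itemize}
\item
$2N+1$ blocks $[\frac m2]$ and $2N-1$ blocks $[-\frac m2]$;
\item
for each nonzero $\delta\in\calG$, one block $\left[\begin{smallmatrix}0&\tau\\\overline{\tau}&0\end{smallmatrix}\right]$, where $\tau=\frac12(1+\rmi)m\sqrt{N}$;
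\item
blocks $[0]$ in all remaining rows.
\end{itemize}
We call the two rows of a $2\times2$ block the first and second \textit{twins} with \textit{tag} $\delta$.
The purpose of $\bfXi_m$ is to produce the diagonal blocks of the final Gram matrix.
We note that
\begin{equation}
\label{eq.traces}
\Tr(\bfXi_m)=m,\qquad\Tr(\bfXi_m^2)=\abs{\calG}Nm^2.
\end{equation}

\begin{definition}
\label{def.scaffold}
Let $\bfP$ be a projection whose vertices are partitioned into \textit{parts} $\calV_i$.
Suppose each $\calV_i$ is identified with $k$ disjoint copies of the rows of $\bfXi_{m_i}$, and that $\bfP$ agrees with $(\rho-\gamma)\bfI+\gamma\bfXi_{m_i}$ on the $1\times1$ and $2\times2$ diagonal blocks of each copy.
The \textit{cell} $(i,j)$ is the set of edges between $\calV_i$ and $\calV_j$, excluding those that join a pair of twins.
We let $\bfE(i,j)$ be the sum of $\abs{\bfP(a,b)}^2$ over all $(a,b)\in\calV_i\times\calV_j$ such that $ab$ is in this cell.
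We call $\bfP$ a \textit{scaffold} of \textit{multiplicity} $k$ if:
\begin{enumerate}
\romani
\item
for each pair of twins $a,a'$ and each other vertex $c$, we have $\abs{\bfP(a,c)}=\abs{\bfP(a',c)}$, and this is zero if $c$ is a twin;
\item
the twins that meet edges of any one cell all have the same tag.
\end{enumerate}
A scaffold is \textit{balanced} if the cells $(i,i)$ are empty and
\begin{equation}
\label{eq.balanced}
\bfE(i,j)=\gamma^2k\abs{\calG}Nm_im_j,\qquad i\neq j.
\end{equation}
\end{definition}

The \textit{reduced graph} of a scaffold is obtained by deleting all second twins.
When we lift a scaffold, we always give twins the same unitary matrix, and we keep the copies of a vertex in its part unless we say otherwise.
Such lifts take balanced scaffolds to balanced scaffolds.
So do direct sums, with corresponding parts merged, and so does complex conjugation, once the names of each pair of twins are exchanged.

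\begin{definition}
\label{def.bundle}
A \textit{bundle} is either a single edge of a cell $(i,j)$, or two edges $ab$ and $a^*b^*$ of that cell, with $a,a^*\in\calV_i$, such that $\bfP(a^*,b^*)/\bfP(a,b)$ is purely imaginary and at most one of the two edges meets a twin.
Its weight is the total weight of its edges.
A \textit{bundling} is a partition of every cell into bundles such that the bundles that meet twins carry at most half the weight of the cell.
It is \textit{$q$-uniform} if every cell $(i,j)$ with $i\neq j$ consists of $q$ bundles of equal weight.
\end{definition}

To apply~\eqref{eq.Pythagoras} we need one bundle in each block, rather than $q$.
The next lemma separates them.
Its use of parallel hyperplanes is modeled on Wilson's method for reducing the index of a design~\cite{Wilson75}.
The point is that $\calG$ does not depend on the number of vertices.

Let $w$ and $q$ be positive integers such that every maximal prime power divisor of $q$ exceeds $2w$.
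Let $\calR$ be the product of the finite fields of these prime power orders, so $\abs{\calR}=q$.
Let $r=64qw^2$, let $\bbA$ be the field of order $4^s$, and put
\begin{equation}
\label{eq.group}
\calG=\bbA\times\calR^{2r+1},\qquad\Omega=\bbA\times\calR^{2r}.
\end{equation}

\begin{lemma}
\label{lem.differences}
If $s$ is sufficiently large in terms of $w$, then for any balanced scaffold of bandwidth at most $w$ with a $q$-uniform bundling, there are maps $\pi_a:\Omega\to\calG$, one for each vertex $a$, such that:
\begin{enumerate}
\romani
\item
if $a,a'$ are first and second twins with tag $\delta$, then $\pi_{a'}=\pi_a+\delta$;
\item
for $i<j$ and every edge $ab$ with $a\in\calV_i$ and $b\in\calV_j$, the map $\pi_a-\pi_b$ is injective and its image depends only on the bundle containing $ab$.
The $q$ images arising from the cell $(i,j)$ partition $\calG$.
\end{enumerate}
\end{lemma}

\begin{proof}
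We define $\pi_a$ on the reduced graph and extend it by (i).
For an edge $e$ of the reduced graph, let $\calN(e)$ be the set of at most $4w$ edges of that graph that share an end with $e$, including $e$.
Each cell has a tag $\delta=(\delta_1,\delta_2)\in\bbA\times\calR^{2r+1}$, namely the tag of the twins it meets, or $0$ if there are none.
A \textit{strip} is a cell together with a coset of $\set{0,\delta_1}$ in $\bbA$.

\textit{Step 1: first coordinates.}
By Lemma~\ref{lem.color}, choose $t(a)\in\bbA$ so that vertices at distance at most $3$ have the same value of $t$ exactly when they lie in the same part.
Next choose $c(a)\in\bbA$ so that
\begin{equation*}
c(a)+c(b)+c(a^*)+c(b^*)\notin\set{0,\delta_1}
\end{equation*}
whenever $ab$ and $a^*b^*$ are distinct edges of one cell that lie in a common $\calN(e)$.
After cancellation, each of these sums involves two or four distinct vertices, and the number of sums involving a given vertex is bounded in terms of $w$.
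So $c$ can be chosen greedily when $s$ is large.
For $e=ab$ and $z\in\bbA$ put
\begin{equation*}
x_e(z)=(t(a)+t(b))z+c(a)+c(b).
\end{equation*}
Adjacent vertices of the reduced graph lie in different parts, so $x_e$ is a permutation of $\bbA$.
Let $S(e,z)$ be the strip of the cell of $e$ that contains $x_e(z)$.
Two edges of $\calN(e)$ in the same cell have the same slope $t(a)+t(b)$.
Thus, for fixed $z$, the edges of $\calN(e)$ have distinct strips.

\textit{Step 2: hyperplanes.}
For each strip $S$ we choose a surjective $\calR$-linear map $\lambda_S:\calR^{2r+1}\to\calR$ with two properties.
First, $\lambda_S(\delta_2)\neq0$ if the tag of its cell has $\delta_2\neq0$.
Second, for all $e$ and $z$, the maps $\lambda_{S(f,z)}$ with $f\in\calN(e)$ are linearly independent over each field factor of $\calR$.
A given strip equals $S(f,z)$ for at most $4q$ pairs $(f,z)$, so it shares an independence condition with at most $4q(4w)^2=r$ other strips.
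We can therefore choose the maps one at a time, over each field separately.
At each step we need only avoid the span of at most $r$ earlier functionals and possibly the annihilator of one nonzero vector, and no vector space is the union of two proper subspaces.

\textit{Step 3: bins.}
Fix a cell $(i,j)$ with $i<j$.
For $x\in\bbA$ in a strip $S$ of this cell, the \textit{bins over $x$} are the $q$ sets $\set{x}\times\lambda_S^{-1}(l)$, $l\in\calR$.
The bins partition $\calG$.
If $\delta\neq0$, translation by $\delta$ permutes the bins and fixes none of them.
For each $x$, we will match the $q$ bundles of the cell with the $q$ bins over $x$.

The bundles that meet twins come in disjoint couples, containing edges $ac$ and $a'c$ where $a,a'$ are first and second twins.
For each couple and each $x$ in turn, choose an unused bin $B$ over $x$ such that $B\pm\delta$ is also unused, where the sign is $+$ if $a\in\calV_i$ and $-$ if $a\in\calV_j$.
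Give $B$ to the bundle of $ac$, and $B\pm\delta$ to that of $a'c$.
Such a $B$ exists: at most $\frac q2$ bundles meet twins, so fewer than $\frac q2$ bins have been used over each of $x$ and $x+\delta_1$.
Match the remaining bundles and bins arbitrarily.

\textit{Step 4: second coordinates.}
Fix $z$.
For each edge $e=ab$ of the reduced graph, with $a$ in the part of smaller index, write $\lambda_e=\lambda_{S(e,z)}$, and let $\set{x_e(z)}\times\lambda_e^{-1}(l_e)$ be the bin over $x_e(z)$ given to the bundle of $e$.
We claim that there are affine maps $f_{a,z}:\calR^{2r}\to\calR^{2r+1}$ such that $f_{a,z}-f_{b,z}$ is a bijection onto $\lambda_e^{-1}(l_e)$ for every such $e$.

It suffices to work over one field factor $\bbF$.
By independence, we can choose the constant terms so that $\lambda_e(f_{a,z}(0))=l_e$ and $\lambda_e(f_{b,z}(0))=0$ for every $e=ab$.
Let $K_a$ be the intersection of the kernels of $\lambda_e$ over the edges $e$ at $a$.
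We take the linear part of $f_{a,z}$ to be a map $L_a:\bbF^{2r}\to K_a$.
Independence over $\calN(e)$ gives $K_a+K_b=\ker\lambda_e$.
Hence the determinant of $L_a-L_b:\bbF^{2r}\to\ker\lambda_e$ is a nonzero polynomial in the coordinates of $L_a$ and $L_b$, of degree at most one in each.
The product of these determinants over all edges has degree at most $2w<\abs{\bbF}$ in each variable, so it is nonzero somewhere.
This proves the claim.

Now put $\pi_a(z,\xi)=(t(a)z+c(a),f_{a,z}(\xi))$.
For each edge $ab$ of the reduced graph, $\pi_a-\pi_b$ is a bijection onto the union of the bins given to its bundle.
By Step~3, the same holds for the edges at second twins.
\end{proof}

\begin{theorem}
\label{thm.flatten}
Let $w$, $q$ and $\calG$ be as in~\eqref{eq.group}, let $k$ be a perfect square, and put $N=k\abs{\Omega}=k\abs{\calG}/q$.
Let $s$ be sufficiently large in terms of $w$, $q$ and $k$.
Suppose there is a balanced scaffold of multiplicity $k$ and bandwidth at most $w$ that has a $q$-uniform bundling, and in which every $m_i$ is $4N$ times a Hadamard order.
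Then there is a projection of size $\abs{\calG}N\sum_im_i$ whose diagonal entries are $\rho$ and whose off-diagonal entries have modulus $\gamma$.
\end{theorem}

\begin{proof}
Take the direct sum of copies of the scaffold indexed by $(\omega,y)\in\Omega\times\calG$.
Using Lemma~\ref{lem.differences}, place copy $(\omega,y)$ of a vertex $a\in\calV_i$ in the \textit{fiber} $(i,y+\pi_a(\omega))$.
A fiber $(i,x)$ then contains one vertex for each $(a,\omega)\in\calV_i\times\Omega$.
We index these $Nm_i$ vertices by a row of $\bfXi_{m_i}$ and an element of $\set{1,\dotsc,k}\times\Omega$.

For large $s$, (F1) shows that $N$ is the square of a Hadamard order.
By (F2) there are three mutually unbiased matrices $\bfA_0,\bfA_1,\bfA_2$ of size $N$.
Then $\bfB_1=\bfA_1^{}\bfA_0^\rmT$, $\bfB_2=\bfA_2^{}\bfA_0^\rmT$ and $\bfB_1^{}\bfB_2^\rmT$ are all flat.
For a fiber in a part with $m_i=m$, let $\bfH$ be the Kronecker product of Hadamard matrices of sizes $4N$ and $\frac m{4N}$, the second of which has $\bfone$ as a column.
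Assign a column $\bfh_a$ of $\bfH$ to each row $a$ of $\bfXi_m$, giving the $4N$ rows with diagonal entry $\pm\frac m2$ the columns of the form $\bfh\otimes\bfone$.
For every other row $a$, map
\begin{equation*}
\bfe_a\otimes\bfx\mapsto m^{-\frac12}\bfh_a\otimes\bfB\bfx,\qquad\bfx\in\bbR^N,
\end{equation*}
where $\bfB=\bfB_2$ if $a$ is a second twin and $\bfB=\bfB_1$ otherwise.
The orthogonal complement of these images is $\bbR^{4N}\otimes\bfone\otimes\bbR^N$, which we identify with $\bbR^{4N^2}\otimes\bfone$.
Map the $N(2N\pm1)$ vertices from the rows with diagonal entry $\pm\frac m2$ to the vectors $(Nm)^{-\frac12}\bff\otimes\bfone$, where $\bff$ runs over the eigenvectors of eigenvalue $\pm2N$ in Lemma~\ref{lem.symmetric Hadamard}.
This defines a real orthogonal matrix on the fiber, with entries $\pm(Nm)^{-\frac12}$.
Conjugate by the direct sum of these matrices.
The result is a projection with three kinds of blocks.

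A diagonal block is $(\rho-\gamma)\bfI+\gamma\bfF\otimes\bfJ$, since the nonzero eigenvalues of $\bfF\otimes\bfJ$ are $\pm2N\frac m{4N}=\pm\frac m2$.
Its diagonal entries are $\rho$ and its other entries are $\pm\gamma$.

For $\delta\neq0$, the fibers $(i,x)$ and $(i,x+\delta)$ were joined only by the twins $a,a'$ with tag $\delta$ and, in the opposite direction, the twins $b,b'$ with tag $-\delta$.
Their block is
\begin{equation*}
\frac{\gamma\tau}{m}\bfh_a^{}\bfh_{a'}^\rmT\otimes\bfB_1^{}\bfB_2^\rmT+\frac{\gamma\overline{\tau}}{m}\bfh_{b'}^{}\bfh_b^\rmT\otimes\bfB_2^{}\bfB_1^\rmT.
\end{equation*}
Its entries are $\frac\gamma2[\pm(1+\rmi)\pm(1-\rmi)]$, which have modulus $\gamma$.

For $i\neq j$, Lemma~\ref{lem.differences}(ii) shows that the fibers $(i,x)$ and $(j,x')$ were joined by one copy of each edge of exactly one bundle.
By~\eqref{eq.balanced}, the weight of this bundle is $\bfE(i,j)/q=\gamma^2(Nm_i)(Nm_j)$.
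By~\eqref{eq.Pythagoras}, every entry of their block has modulus $\gamma$.
\end{proof}

\subsection{Making the bundles uniform}

The following lemma lets us cut one edge into prescribed pieces while splitting the edges around it evenly.

\begin{lemma}
\label{lem.cut}
Let $y_0,\dotsc,y_p\in\bbC$ satisfy $\sum_j\abs{y_j}^2=1$ and $y_0\neq0$.
Then there are flat unitary matrices $\bfU,\bfV$ of size $2^p$, and disjoint sets $Z_0,\dotsc,Z_p$ of $2^p$ positions each, such that the entries of $\bfU\bfV^*$ in $Z_j$ lie in $\set{\pm y_j,\pm\overline{y_j}}$ and all its other entries are zero.
\end{lemma}

\begin{proof}
For $p=0$ take $\bfU=[y_0]$ and $\bfV=[1]$.
For $p>0$ write $y_p=\overline{\zeta}\sin\theta$ with $\abs{\zeta}=1$ and $0\leq\theta<\frac\pi2$.
By induction, take $\bfU,\bfV$ for the numbers $y_j/\cos\theta$, $j<p$, and put $\bfO=\bfU\bfV^*$.
The matrices
\begin{equation*}
\bfO'=\begin{bmatrix}\cos\theta\,\bfO&y_p\bfI\\-\overline{y_p}\bfI&\cos\theta\,\bfO^*\end{bmatrix},
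\qquad
\bfV'=\frac1{\sqrt2}\begin{bmatrix}\bfV&\bfV\\\rmi\zeta\bfU&-\rmi\zeta\bfU\end{bmatrix}
\end{equation*}
are unitary, $\bfO'$ has the required entries, and $\bfV'$ is flat.
Since $\bfO\bfV=\bfU$ and $\bfO^*\bfU=\bfV$,
\begin{equation*}
\bfU':=\bfO'\bfV'=\frac1{\sqrt2}\begin{bmatrix}e^{\rmi\theta}\bfU&e^{-\rmi\theta}\bfU\\\rmi\zeta e^{\rmi\theta}\bfV&-\rmi\zeta e^{-\rmi\theta}\bfV\end{bmatrix}
\end{equation*}
is flat as well.
\end{proof}

We have no control over the phases of the edges around the one we cut.
They will be bundles by themselves, so their weights must be correct in advance.

\begin{definition}
\label{def.prepared}
Let $C$ and $T$ be positive integers, let $\eta>0$, and put $p=C+3$.
The \textit{unit} of a cell $(i,j)$ of a balanced scaffold is $u=\bfE(i,j)/T$.
A \textit{cutter} is a set of four vertices, labeled $1,2,3,4$ and containing no twin, such that $\bfP(1,2)\geq\frac\eta2$, $\bfP(1,3)=\bfP(1,4)=0$, and the weight of every edge leaving the set is $2^p$ times a perfect square times the unit of its cell.
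The scaffold is \textit{$(C,T,\eta)$-prepared} if:
\begin{enumerate}
\romani
\item
its bandwidth is at most $C$, and every cell has at most $C$ edges;
\item
in every cell, the edges that meet twins carry at most a quarter of the weight;
\item
for each cell $(i,j)$ with $i<j$ we can choose a cutter whose edge $12$ lies in that cell, in such a way that the chosen cutters are disjoint and no edge joins two of them.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem.uniform}
Let $T$ be sufficiently large in terms of $C$ and $\eta$, and let $k_0$ be a positive integer.
Then there are $w$, $q$ and $k$, depending only on $C$, $T$ and $k_0$, with the following properties.
The integer $k$ is a square, and every maximal prime power divisor of $q$ exceeds $2w$.
Moreover, from any $(C,T,\eta)$-prepared scaffold of multiplicity $k_0$ we can construct a balanced scaffold with the same $m_i$ that has multiplicity $k$, bandwidth at most $w$, and a $q$-uniform bundling.
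\end{lemma}

\begin{proof}
\textit{Step 1: cutting.}
Fix a cell, with unit $u\leq C/T$, and consider its chosen cutter.
We read all entries of the cell with the row index in the part that contains vertex $1$.
Call an edge of the cell \textit{plain} if it is not this edge $12$ and does not leave any chosen cutter.
For a plain edge $e$ with entry $z_e$, put
\begin{equation*}
s_e=\lceil\abs{z_e}/\sqrt{u}\,\rceil,\qquad D_e=s_e^2u-\abs{z_e}^2\leq2\sqrt{u}+u.
\end{equation*}
For large $T$ we have $\sum_eD_e<\eta^2/16\leq\frac14\bfP(1,2)^2$.
The total weight of the cell is $Tu$, and the edges leaving cutters have weights that are integer multiples of $u$.
Hence $\bfP(1,2)^2-\sum_eD_e$ is a positive integer multiple of $u$.
Write it as $(t_0^2+t_1^2+t_2^2+t_3^2)u$ with nonnegative integers $t_j$ and $t_0\neq0$.
Apply Lemma~\ref{lem.cut} to the numbers
\begin{equation*}
\frac{t_j\sqrt{u}}{\bfP(1,2)}\quad(0\leq j\leq3),
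\qquad
\frac{\rmi z_e\sqrt{D_e}}{\abs{z_e}\,\bfP(1,2)}\quad(e\text{ plain}),
\end{equation*}
padded with zeros to a list of length $p+1$.
Assign the resulting $\bfU$ to vertex $1$ and $\bfV$ to vertices $2,3,4$.
Do this for every cell, and assign $\bfI$ to all other vertices.
Let $\bfP'$ be the corresponding lift, and consider the balanced scaffold $\bfP'\oplus\overline{\bfP'}$.

A plain edge $e$ has become $2^p$ edges with entry $z_e$ and $2^p$ edges with entry $\overline{z_e}$.
If $D_e>0$, the edge $12$ supplies $2^p$ edges with entries $\pm\rmi z_e\sqrt{D_e}/\abs{z_e}$ and $2^p$ edges with the conjugate entries.
We pair these off into bundles of weight $s_e^2u$.
Every remaining edge is a bundle by itself.
Such an edge comes from a plain edge with $D_e=0$, or has weight $t_j^2u$, or comes from an edge leaving a cutter.
In the last case its weight is $2^{-p}$ times the original weight, because $\bfU$ and $\bfV$ are flat.

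So every bundle has weight $s^2u$ for an integer $s$ with $1\leq s\leq\sqrt{T}$, which we call the \textit{level} of its edges.
Edges $ac$ and $a'c$ at twins $a,a'$ have the same level.
By Definition~\ref{def.prepared}(ii) and the bound on $\sum_eD_e$, we have a bundling.

\textit{Step 2: splitting.}
The degrees are now at most some $\Delta$ that depends only on $C$.
By (F1) and (F2), choose $h$ such that for every positive integer $s\leq\sqrt{T}$, the number $h/s$ is an integer and there are $2\Delta+1$ mutually unbiased matrices of size $(h/s)^2$.
Partition the edges of the reduced graph into $2\Delta$ matchings, some possibly empty.
For each matching and each $s\leq\sqrt{T}$, contract the edges of level $s$ in that matching, and properly color the resulting graph with these $2\Delta+1$ matrices.
Let $\bfU_a$ be the Kronecker product of all the matrices given to $a$, and give each second twin the same $\bfU_a$ as its first twin.
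These matrices are real orthogonal, of size $\ell=\prod_s(h/s)^{4\Delta}$.

For an edge $ab$ of level $s$, one Kronecker factor of $\bfU_a^{}\bfU_b^\rmT$ is an identity matrix of size $(h/s)^2$, and the other factors are flat.
So $\bfU_a^{}\bfU_b^\rmT$ has $\ell^2s^2/h^2$ nonzero entries, each equal to $\pm h/(s\sqrt{\ell})$.
In the corresponding lift, a bundle of weight $s^2u$ thus becomes $\ell^2s^2/h^2$ bundles of weight $h^2u/\ell$.
This weight does not depend on $s$.
The lift therefore has a $q'$-uniform bundling and multiplicity $k'$, where
\begin{equation*}
q'=2^{p+1}T\ell^2/h^2,\qquad k'=2^{p+1}\ell k_0.
\end{equation*}
Its bandwidth is at most $w=2^p\ell(C+1)$.
Finally, take the direct sum of $k'(k'q')^{2w}$ copies of it.
This multiplies both $k'$ and $q'$ by that number and does not change the bandwidth, so the resulting $k$ and $q$ are as required.
\end{proof}

\subsection{Constructing prepared scaffolds}

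A \textit{gadget} is a projection $\bfG$ whose indices are divided into \textit{inner} and \textit{outer} ones.
If $\bfLambda$ is positive definite and $\bfX\bfX^*=\bfLambda-\bfLambda^2$, then the rows of $[\bfLambda^{\frac12}\ \ \bfLambda^{-\frac12}\bfX]$ are orthonormal.
So
\begin{equation}
\label{eq.gadget}
\bfG=\begin{bmatrix}\bfLambda&\bfX\\\bfX^*&\bfX^*\bfLambda^{-1}\bfX\end{bmatrix}
\end{equation}
is a gadget, whose inner indices are those of $\bfLambda$.
The next lemma corrects the diagonal on the outer indices.
It is a variant of spectral tetris~\cite{CasazzaFMWZ11,CasazzaFHWZ12}, and it is the reason that $d$ can be arbitrary.

\begin{lemma}
\label{lem.tetris}
Let $K$ be a positive integer with $2\leq K\rho'\leq K-2$.
Given a list of gadgets, replace each outer index $c$ with a \textit{tuple} of $K$ vertices, and list the tuples in order.
Suppose that the inner diagonal entries of the gadgets, together with $\rho'$ for each vertex of each tuple, sum to an integer.
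Then there is a projection $\bfP$ on the inner indices and the vertices of the tuples such that:
\begin{enumerate}
\romani
\item
$\bfP$ agrees with each gadget $\bfG$ on its inner indices, and has entry $\bfG(a,c)/\sqrt{K}$ between an inner index $a$ of $\bfG$ and each vertex of a tuple $c$ of $\bfG$;
\item
every vertex of a tuple has diagonal entry $\rho'$;
\item
every edge between different gadgets joins two consecutive tuples.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bfP_1$ be the image of the direct sum of the gadgets under the isometry that fixes each inner basis vector and sends $\bfe_c$ to the vector $K^{-\frac12}\bfone$ on the tuple $c$.
Starting at $0$, lay down consecutive intervals $I_c$ of lengths $K\rho'-\bfG(c,c)\in[1,K-2]$.
Every gadget has integer trace, so their total length is an integer $L$.
Let $\bff_0,\dotsc,\bff_{K-2}$ be the nonconstant columns of the unitary Fourier matrix of size $K$.
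For $j=1,\dotsc,L$, let $\bfx_j$ vanish on the inner indices and equal
\begin{equation*}
\abs{I_c\cap[j-1,j]}^{\frac12}\,\bff_{j\bmod(K-1)}
\end{equation*}
on each tuple $c$.
Each $I_c$ overlaps at most $K-1$ consecutive unit intervals, so the $\bfx_j$ are orthonormal.
They are also orthogonal to the range of $\bfP_1$.
Thus $\bfP=\bfP_1+\sum_j\bfx_j^{}\bfx_j^*$ is a projection satisfying (i).
Its diagonal on the tuple $c$ is $(\bfG(c,c)+\abs{I_c})/K=\rho'$.
Since every $I_c$ has length at least $1$, each $\bfx_j$ is supported on at most two consecutive tuples, which gives (iii).
\end{proof}

\begin{lemma}
\label{lem.scaffold}
Let $0<\varepsilon\leq\frac12$ and $\eta=\varepsilon/100$.
There are positive integers $C$, $Q$, $k_0$ and $T_0$, depending only on $\varepsilon$, with the following property.
Take any integer $T\geq T_0$, any $N$, and any $\calG$ with $\abs{\calG}\geq4/\varepsilon^2$, and put $\nu=Q\abs{\calG}N$.
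Let $n$ be a multiple of $16N$ that is sufficiently large in terms of these choices, let $d$ be an integer with $\varepsilon n\leq d\leq\frac n2$, and put
\begin{equation}
\label{eq.rho gamma}
\rho=\frac dn,\qquad\gamma^2=\frac{\rho(1-\rho)}{\nu n-1}.
\end{equation}
Then there is a $(C,T,\eta)$-prepared scaffold of multiplicity $k_0$ in which $\sum_im_i=Qn$ and every $m_i$ is $4N$ times a Hadamard order.
\end{lemma}

\begin{proof}
Let $\rho'=\rho-\gamma$ and $K=\lceil4/\varepsilon\rceil$, so that $2\leq K\rho'\leq K-2$ for large $n$.
Let $g\geq8$ be a multiple of $4$, to be fixed in Step~5 in terms of $\varepsilon$ alone.
Put $W=g(12K+4)+2K$, let $Q>8(W+2)$ be a prime, and put
\begin{equation*}
k_1=2\cdot W!+1,\qquad k_0=k_1Q(Q-1).
\end{equation*}
Below, $o(1)$ refers to $n\to\infty$, uniformly in $d$.
The constants implied by $O(\cdot)$ depend only on $K$.
In particular, they do not depend on $g$.

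\textit{Step 1: the sizes of the parts.}
Choose a prime $v=(1+o(1))\sqrt{n/(W+\frac12)}$.
Write the odd integer $\frac n{8N}-v$ as $\mu v$, so $\mu\to\infty$.
Using only the nearest primes on either side of $\mu$, choose $v-3$ primes whose sum is $(v-3)\mu+o(\mu)$.
What remains of $\mu v$ is odd and equals $(3+o(1))\mu$, so (F3) writes it as a sum of three more primes.
Call these $v$ primes $p_i$, $i\in\bbF_v$, and put $m_i=8N(p_i+1)$.
Then
\begin{equation}
\label{eq.sizes}
\sum_{i\in\bbF_v}m_i=n,\qquad m_i=(W+\tfrac12+o(1))v,\qquad\gamma^2\nu m_im_j=\rho(1-\rho)(W+\tfrac12)+o(1).
\end{equation}
The $m_i$ take at most five values, and each is $4N$ times a Hadamard order by (F1).

\textit{Step 2: two kinds of gadgets.}
A \textit{main gadget} has four inner and twelve outer indices.
Let $\bfLambda=\rho'\bfI+\bfY$, where $\bfY$ is real symmetric, its entries on the edges $12$, $23$, $24$ and $34$ lie in $[\frac\eta2,2\eta]$, and its other entries are zero.
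This matrix is positive definite.
For $a=1,\dotsc,4$, define $\xi_a>0$ by
\begin{equation}
\label{eq.paw}
6K\xi_a^2=(\bfLambda-\bfLambda^2)(a,a)=\rho'(1-\rho')-\sum_b\bfY(a,b)^2.
\end{equation}
For $a\neq b$ we have $\abs{(\bfLambda-\bfLambda^2)(a,b)}\leq3\eta<\frac\varepsilon{10}\leq2K\xi_a\xi_b$, so this entry equals $2K\xi_a\xi_b\cos\theta_{ab}$ for some real $\theta_{ab}$.
Let $\bfX$ have the twelve columns $\sqrt{K}(\xi_a\bfe_a+e^{\pm\rmi\theta_{ab}}\xi_b\bfe_b)$, $a<b$.
Then $\bfX\bfX^*=\bfLambda-\bfLambda^2$, and we use~\eqref{eq.gadget}.
After Lemma~\ref{lem.tetris} is applied, every edge from the inner vertex $a$ to a tuple has weight $\xi_a^2$.

The \textit{standard} main gadget has $\eta$ on all four edges.
These edges form a triangle with a pendant edge, so~\eqref{eq.paw} is an invertible affine relation between the four numbers $\bfY(a,b)^2$ and the four numbers $\xi_a^2$.
Hence we can prescribe the $\xi_a$ freely within some distance of their standard values, and this distance depends only on $\varepsilon$.

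A \textit{filler gadget} has two outer indices and at most two inner ones.
If it has no inner index, it is the zero matrix.
Otherwise it is~\eqref{eq.gadget}, where $\bfLambda$ is one diagonal block of some $\rho'\bfI+\gamma\bfXi_{m_i}$.
By~\eqref{eq.sizes}, the entries of $\gamma\bfXi_{m_i}$ have modulus at most $\abs{\calG}^{-\frac12}\leq\frac\varepsilon2$, so the eigenvalues $\lambda$ of $\bfLambda$ lie in $(0,1)$.
We take the columns of $\bfX$ to be orthonormal eigenvectors of $\bfLambda$ multiplied by $\sqrt{\lambda-\lambda^2}$, adding a zero column in the $1\times1$ case.
In the $2\times2$ case these eigenvectors are flat, which gives Definition~\ref{def.scaffold}(i).

\textit{Step 3: windows.}
For each $(x,y)\in\bbF_v^2$ we form a \textit{window} of $g$ main gadgets and one filler gadget.
Apart from the inner vertices of the filler, a window has $W$ vertices, which we call \textit{regular}.
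For fixed $x$, let the fillers of the $v$ windows $(x,y)$ contain all the nonzero blocks of $\bfXi_{m_x}$, and enough zero blocks to make $m_x-Wv$ inner vertices in total.
This is possible because $m_x-Wv=(\frac12+o(1))v$.
We number the nonzero elements of $\calG$, and put the twins with the $l$th tag in the window with $y=(W+1)^l$.

List the windows with $y=0$ first, in any order.
Then, for $y=1,\dotsc,v-1$ in turn, list those with $x=0,(W+1)y,2(W+1)y,\dotsc,-(W+1)y$.
By~\eqref{eq.traces}, the prescribed diagonal entries sum to $n\rho'+\gamma n=d$.
So for any choice of the main gadgets, Lemma~\ref{lem.tetris} gives an $n\times n$ projection of bandwidth less than $2(W+2)$.
We call it a \textit{chain}.

To \textit{place} a chain, give the regular vertices of each window the \textit{positions} $1,\dotsc,W$ in some order, and give the inner vertices of its filler the position $0$.
Put a vertex with position $t$ in the window $(x,y)$ into the part $x+ty$.
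The part $i$ then receives exactly one copy of the rows of $\bfXi_{m_i}$.
We need two facts about any $i,j\in\bbF_v$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
For $t\neq t'$, exactly one window sends positions $t$ and $t'$ to $i$ and $j$.
\item
For any $t,t'$, at most three windows send position $t$ to $i$ while the next window sends position $t'$ to $j$.
\end{enumerate}
Fact (a) is clear.
For (b), a window with $y=0$ is determined by $i=x$.
The last window with a given $y\neq0$ is determined by $i=(t-W-1)y$.
Any other window is determined by $i=x+ty$ and $j=x+(W+1+t')y$.

An edge of a cell that meets a twin with the $l$th tag joins parts that differ by $\pm t(W+1)^l$ for some $1\leq t\leq W$.
For large $v$ these differences determine $l$, which gives Definition~\ref{def.scaffold}(ii).

\textit{Step 4: a scaffold of multiplicity $k_1$.}
We take the direct sum of one \textit{tuned} chain and $W!$ \textit{doubled} chains.

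In the tuned chain, we give the inner vertices $1$ and $2$ of the first main gadget of each window the positions $1$ and $2$.
We give the $12K$ vertices in the tuples of that gadget positions whose parts $j$ all have the same value of $m_j$.
This is possible because $W-2\geq5\cdot12K$.
If the inner vertex $a$ of this gadget lies in the part $i$, we round $\xi_a$ from its standard value to the nearest integer multiple of
\begin{equation}
\label{eq.tuning}
\bigl(2^{C+3}\gamma^2k_0\abs{\calG}Nm_im_j/T\bigr)^{\frac12}.
\end{equation}
The constant $C$ is fixed in Step~6 in terms of $W$ and $Q$ alone.
By~\eqref{eq.sizes}, the quantity~\eqref{eq.tuning} is at most $(2^{C+3}k_0/T)^{\frac12}$, so Step~2 allows this rounding when $T_0$ is large.
All other main gadgets are standard.

Next fix one chain whose main gadgets are all standard.
For each of the $W!$ orderings of the regular vertices of a window, place two copies of this chain, using that ordering in every window.
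Assign each of the four pairs $(\sigma,\sigma')\in\set{\sigma_1,\sigma_2}^2$ to $\frac g4$ of the main gadgets of a window, in the same way for all windows.
Consider a main gadget with the pair $(\sigma,\sigma')$, whose inner vertices $1$ and $2$ lie in parts $i$ and $j$.
Move the second copy of vertex $1$ to the part $\sigma(i)$, and the second copy of vertex $2$ to $\sigma'(j)$.
Since $\sigma$ and $\sigma'$ are permutations, doing this in all windows does not change the sizes of the parts.
Then conjugate the two copies of vertex $1$ by a real rotation through an angle $\theta$, which we may choose separately for each main gadget of each doubled chain.

These rotations form a lift, so they do not change the diagonal.
Every neighbor of vertex $1$ other than vertex $2$ has both copies in one part, so only the edge $12$ makes $\bfE$ depend on $\theta$.
It contributes $\eta^2\cos^2\theta$ to each of $(i,j)$ and $(\sigma(i),\sigma'(j))$, and $\eta^2\sin^2\theta$ to each of $(\sigma(i),j)$ and $(i,\sigma'(j))$, and likewise to the transposed pairs.
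Relative to $\theta=\frac\pi4$, the angle $\theta$ therefore adds
\begin{equation}
\label{eq.rotation}
\tfrac12\eta^2\cos(2\theta)(\bfZ+\bfZ^\rmT)
\end{equation}
to $\bfE$, where $\bfZ$ is as in~\eqref{eq.moves}.
By (a), each $(i,\sigma,j,\sigma')$ arises from exactly $\frac g4W!$ rotations.

\textit{Step 5: choosing the angles.}
We claim that the angles can be chosen so that $\bfE$ equals the matrix
\begin{equation*}
\bfE_*(i,j)=k_1\gamma^2\nu m_im_j\cdot\begin{cases}1,&i\neq j,\\1-1/Q,&i=j.\end{cases}
\end{equation*}
First, the two matrices have the same row sums.
Let $\bfA=\rho\bfI+\gamma(\bfXi_{m_i}-\bfI)$.
By~\eqref{eq.row}, \eqref{eq.traces} and~\eqref{eq.rho gamma},
\begin{align*}
\sum_j\bfE(i,j)=k_1\Tr(\bfA-\bfA^2)
&=k_1\bigl[m_i\rho(1-\rho)-\gamma^2m_i(\abs{\calG}Nm_i-1)\bigr]\\
&=k_1\gamma^2\nu m_i(n-m_i/Q)=\sum_j\bfE_*(i,j).
\end{align*}

Now set every angle to $\frac\pi4$.
We show that the entries of $\bfE$ are within $O(W!)$ of a common value.
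By (a) and (b), the tuned chain contributes $O(W^2)$ to each entry.
The edges of the doubled chains are of three kinds.
\begin{itemize}
\item
The edges at inner vertices of main gadgets have the same weights in every window.
By (a), and since $\sigma$ and $\sigma'$ are permutations, they contribute exactly the same amount to every entry.
\item
The edges that meet an inner vertex of a filler or join two windows involve $O(1)$ pairs of positions in each doubled chain.
By (a) and (b), they contribute $O(W!)$ to each entry in total.
\item
The remaining edges join two tuple vertices of one window.
Let $\beta(x,y)$ be the sum of $\abs{\bfP(a,b)}^2$ over the ordered pairs of distinct tuple vertices in the window $(x,y)$ of the fixed chain.
Summing~\eqref{eq.row} over these vertices, and using the description of the first two kinds of edges, gives $\beta(x,y)=\beta+O(1)$ for some $\beta$ independent of $(x,y)$.
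By (a), the contribution to $\bfE(i,j)$, summed over all orderings, is $2(W-2)!$ times the sum of $W(W-1)$ values $\beta(x,y)$, one for each pair of distinct positions.
This is $2\beta W!+O(W!)$.
\end{itemize}
By~\eqref{eq.sizes} and the fact that $Q>W$, the entries of $\bfE_*$ are also within $O(W!)$ of a common value.
Since the row sums agree, $\bfD=\bfE_*-\bfE$ satisfies $\bfD\bfone=0$ and $\norm{\bfD}_\infty=O(W!)$.
Lemma~\ref{lem.flow} expresses $\bfD$ in terms of the matrices $\bfZ+\bfZ^\rmT$, with coefficients $O(W!)$.
By~\eqref{eq.rotation}, the angles can produce any coefficients of modulus at most $\frac18\eta^2gW!$.
Since the implied constants do not depend on $g$, the claim follows once $g$ is large in terms of $\varepsilon$.
We also take $g$ large enough that the edges meeting twins, which contribute $O(W!)$ to each entry, carry at most a quarter of $\bfE_*(i,j)$.
This is possible by~\eqref{eq.sizes}.

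\textit{Step 6: emptying the diagonal cells.}
Our scaffold has bandwidth at most $4(W+2)$.
By Lemma~\ref{lem.color}, choose $t(a)\in\bbF_Q$ so that adjacent vertices have the same value exactly when they lie in the same part.
Let $c(a)\in\bbF_Q$ be a proper coloring of the reduced graph, extended so that twins have the same color.
Take the direct sum of copies of the scaffold indexed by $(x,y,z)\in\bbF_Q^3$ with $z\neq0$.
Put copy $(x,y,z)$ of $a\in\calV_i$ into a new part
\begin{equation*}
(i,\ x+t(a)y+c(a)z)\in\bbF_v\times\bbF_Q.
\end{equation*}
Twins stay together, and each new part $(i,l)$ receives $Q(Q-1)$ copies of each vertex of $\calV_i$.
So we have a scaffold of multiplicity $k_0$, in which each $m_i$ now occurs $Q$ times.

If $ab$ is in the cell $(i,j)$ with $i\neq j$, then $t(a)\neq t(b)$, and $Q-1$ copies of $(a,b)$ lie in each pair of parts $((i,l),(j,l'))$.
If $ab$ is in the cell $(i,i)$, then $t(a)=t(b)$ and $c(a)\neq c(b)$.
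In that case $Q$ copies of $(a,b)$ lie in each pair $((i,l),(i,l'))$ with $l\neq l'$, and none lies within one part.
So the new diagonal cells are empty, and every other new cell has weight
\begin{equation*}
(Q-1)k_1\gamma^2\nu m_im_j=\gamma^2k_0\abs{\calG}Nm_im_j.
\end{equation*}
Thus the new scaffold is balanced.

By (a) and (b), its bandwidth and the number of edges in any cell are at most some $C$ that depends only on $W$ and $Q$.
Definition~\ref{def.prepared}(ii) holds by Step~5.
By~\eqref{eq.tuning}, the inner vertices of every copy of a rounded gadget form a cutter.
By (a), every old cell, including each cell $(i,i)$, contains the edge $12$ of a rounded gadget.
Hence every new cell between distinct parts contains a copy of such an edge.
Inner vertices of different gadgets are never adjacent, so Definition~\ref{def.prepared}(iii) holds.
\end{proof}

\subsection{The main result}

\begin{theorem}
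\label{thm.main}
For every $\varepsilon>0$ there is a positive integer $M$ such that a complex $\ETF(d,n)$ exists whenever $d$ and $n$ are positive multiples of $M$ with $\varepsilon\leq\frac dn\leq1-\varepsilon$.
\end{theorem}

\begin{proof}
We may assume $\varepsilon\leq\frac12$.
We choose the constants in the following order.
Lemma~\ref{lem.scaffold} gives $\eta$, $C$, $Q$, $k_0$ and $T_0$.
Fix $T\geq T_0$ large enough for Lemma~\ref{lem.uniform}, which then gives $w$, $q$ and $k$.
None of these depends on $\calG$ or $N$.
Now define $\calG$ and $N$ as in Theorem~\ref{thm.flatten}, with $s$ large enough for that theorem and for $\abs{\calG}\geq4/\varepsilon^2$.
Put $\nu=Q\abs{\calG}N$, and let $n_0$ be a positive integer such that Lemma~\ref{lem.scaffold} applies for $n\geq n_0$.
All of these depend only on $\varepsilon$.

Let $n\geq n_0$ be a multiple of $16N$, and let $d$ be an integer with $\varepsilon n\leq d\leq\frac n2$.
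Applying Lemma~\ref{lem.scaffold}, Lemma~\ref{lem.uniform} and Theorem~\ref{thm.flatten} in turn gives a projection of size $\abs{\calG}NQn=\nu n$ whose diagonal entries are $\frac dn$ and whose off-diagonal entries have constant modulus.
So an $\ETF(\nu d,\nu n)$ exists.
Passing to $\bfI-\bfP$ covers $\frac n2\leq d\leq(1-\varepsilon)n$.
We can therefore take $M=16N\nu n_0$.
\end{proof}

The construction is inherently complex.
The bundles, the flat matrices of Lemma~\ref{lem.cut} and the entries $\tau$ all rely on the fact that a real and an imaginary number add in quadrature.
No real analog of Theorem~\ref{thm.main} is possible, as the next corollary shows.

\section{Consequences and open problems}

\subsection{Counting the sizes of ETFs}

The $\ETF(19,76)$ of~\cite{FickusMJ16} has a size that no real ETF has.
It turns out that this is true of almost all sizes of complex ETFs.

\begin{corollary}
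\label{cor.density}
There is a constant $c>0$ such that, for all large $x$, a complex $\ETF(d,n)$ exists for at least $cx^2$ pairs with $1<d<n\leq x$.
All but $x^{1+o(1)}$ of the pairs for which one exists violate~\eqref{eq.divisibility} and admit no real ETF.
In particular, Fickus's conjecture is false.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm.main} with $\varepsilon=\frac13$.
If $d$ divides $(n-d)(n-1)$, then $d$ divides $n(n-1)$.
By the divisor bound, this leaves $x^{o(1)}$ values of $d$ for each $n$, and the same argument applies to $n-d$.
If $n-1$ divides $d(n-d)$, then it divides $d(d-1)$, which leaves $x^{o(1)}$ values of $n$ for each $d>1$.
So only $x^{1+o(1)}$ pairs satisfy~\eqref{eq.divisibility}.
Finally, a real $\ETF(d,n)$ with $1<d<n$ has $n=d+1$, or $n=2d$, or an integer as the reciprocal of its coherence~\cite{SustikTDH07}.
In each case $n-d$ divides $d(n-1)$, so~\eqref{eq.divisibility} holds.
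\end{proof}

Conference matrices give infinitely many ETFs of redundancy $2$.
Theorem~\ref{thm.main} gives a full arithmetic progression of dimensions for every possible redundancy.

\begin{corollary}
For every rational $r>1$ there is a positive integer $D$ such that a complex $\ETF(d,rd)$ exists for every positive multiple $d$ of $D$.
\end{corollary}

\begin{proof}
Take $\varepsilon=\min\set{\frac1r,1-\frac1r}$, and let $D$ be $M$ times the denominator of $r$.
\end{proof}

\subsection{Packings of arbitrary size}

Every pair $(d,n)$ in our range is within a bounded distance of the size of an ETF.
This determines the optimal coherence very accurately, with no divisibility assumption.

\begin{corollary}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for all positive integers $d,n$ with $\varepsilon\leq\frac dn\leq1-\varepsilon$, there are $n$ unit vectors in $\bbC^d$ with coherence at most
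\begin{equation*}
\Bigl(1+\frac{C_\varepsilon}n\Bigr)\biggl[\frac{n-d}{d(n-1)}\biggr]^{\frac12}.
\end{equation*}
\end{corollary}

\begin{proof}
By enlarging $C_\varepsilon$, we may assume $n$ is large.
Let $M$ be given by Theorem~\ref{thm.main} for $\frac\varepsilon2$.
Round $d$ down and $n$ up to multiples $d'$ and $n'$ of $M$.
Then an $\ETF(d',n')$ exists, and we regard $n$ of its vectors as lying in $\bbC^d$.
Each of $d'$, $n'-d'$ and $n'-1$ differs by at most $2M$ from its unprimed counterpart, which is at least $\varepsilon n$.
So the two Welch bounds have ratio at most $1+C_\varepsilon/n$.
\end{proof}

Our method cannot remove the modulus $M$, because each of its stages replaces a projection with several copies of itself.
On the other hand, we know of no obstruction.

\begin{problem}
Given $\varepsilon>0$, does a complex $\ETF(d,n)$ exist for all sufficiently large $n$ and all $d$ with $\varepsilon\leq\frac dn\leq1-\varepsilon$?
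\end{problem}

The method also says little about small frames or rapidly growing redundancy.
The gap found in~\cite{FickusJM26} shows that obstructions do appear when $n$ is close to $d^2$.

\begin{problem}
For which $\alpha\in(1,2]$ do complex ETFs exist for a positive proportion of the pairs with $d<n\leq d^\alpha$?
What is the smallest ETF that violates~\eqref{eq.divisibility}?
\end{problem}

\end{document}
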